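\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\X}{\mathbb X}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\md}{\mathcal D}
\newcommand{\mc}{\mathcal C}
\newcommand{\mt}{\mathcal T}
\newcommand{\ms}{\mathcal S}
\newcommand{\mP}{\mathcal P}
\newcommand{\T}{\mathsf T}
\newcommand{\Art}{\mathfrak A}
\newcommand{\lp}{{}^{\perp}}

\begin{document}

\title{Spherical twists of tubular type and elliptic Artin groups}
\author{Claude}
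\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be a weighted projective line of tubular type. We determine all relations among the spherical twists which exceptional sheaves induce on the Calabi--Yau categories of $\X$. It follows that the elliptic Artin groups of types $E_6,E_7,E_8$ act faithfully in dimension at least three, and that in dimension two the kernel is the centre. Hence the corresponding spaces of stability conditions are simply connected, and the symplectic monodromy of a simple elliptic singularity in at least five variables is injective.
\end{abstract}

\maketitle

\section{Introduction}

Spherical twists were introduced by Seidel and Thomas~\cite{ST} as the algebraic counterpart of Dehn twists. Finding all relations among a given family of twists is a basic problem, with two geometric applications. It decides whether spaces of stability conditions are simply connected. It also tests whether the symplectic monodromy of a singularity~\cite{Ar} is injective. For simple singularities the twists generate the Artin group of the Dynkin diagram, by Khovanov--Seidel~\cite{KS}, Seidel--Thomas~\cite{ST}, Brav--Thomas~\cite{BT} and Qiu--Woolf~\cite{QW}. Affine type $A$ was treated by Ishii, Ueda and Uehara~\cite{IUU}, and pairs of twists by Keating~\cite{Ke}.

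The next singularities in Arnold's list are the simple elliptic ones. The fundamental groups of their discriminant complements are the \emph{elliptic Artin groups}~\cite{Lo,vdL,Ya}. The Garside methods used in Dynkin type do not apply directly, since the standard elliptic Artin monoids need not be cancellative ({\it cf.}~\cite{Sa,Ne}). These singularities correspond to weighted projective lines $\X$ of tubular type. For $N\ge2$, let $\md_N$ be the $N$-Calabi--Yau category of $\X$ (see Section~\ref{cy}). For every weighted projective line, Shiraishi, Takahashi and Wada~\cite{STW} constructed a surjection from the associated Artin group onto a group of twists of $\md_2$. They conjectured that it is injective or, in geometric terms, that the space of stability conditions is simply connected. In tubular type, Rota~\cite{Ro} proved that a component $\Stab^\dagger$ of the space of normalized stability conditions covers the regular orbit space of the elliptic Weyl group.

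We settle the problem for the three simple elliptic hypersurface singularities. The geometric form of the conjecture holds, and the algebraic form holds after a correction by the centre.

\begin{thm}[see Theorem~\ref{main} and Corollary~\ref{stab}]\label{A}
Let $\X$ have weight type $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, and let $\Art$ be its elliptic Artin group.
\begin{itemize}
\item[(1)] For $N\ge3$, the action of $\Art$ on $\md_N$ by spherical twists is faithful.
\item[(2)] For $N=2$, its kernel is the centre of $\Art$, which is infinite cyclic.
\item[(3)] The space $\Stab^\dagger$ is simply connected.
\end{itemize}
\end{thm}

We also obtain a solution of the word problem in $\Art$, and the injectivity of the symplectic monodromy of simple elliptic singularities in at least five variables (Corollary~\ref{symp}). To our knowledge, such injectivity was previously known only for simple singularities.

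These results come from a statement about a graded category $\mc$, which is built from copies $\iota\md\{m\}$, $m\in\mathbb Z$, of $\md=\md^b(\coh\X)$. Let $G$ be the group with one generator for each exceptional sheaf and one relation for each mutation. Let $\Delta\in G$ be the product over a full exceptional sequence.

\begin{thm}[see Theorem~\ref{graded}]\label{B}
Let $\X$ be of any tubular type. If $g\in G$ maps $\iota\md$ into $\iota\md\{m\}$, then $g=\Delta^m$.
\end{thm}

We identify $G$ with $\Art$ only for the three types of Theorem~\ref{A}. Wild weight types are not treated.

We use a slope test and a perpendicular reduction from Geng's proof~\cite{Ge} that the tilting bundles of tubular type are connected by mutations. Geng mutates at summands of extremal slope and controls the process in a perpendicular category, where homogeneous tubes detect slopes. We mutate at the extremal slice of an object of $\mc$. The same slope test shows that each obstruction to doing so is confined to one slope, so it can be removed inside a single tubular family.

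Two further ideas are borrowed. Reading a normal form in Bessis' dual generators~\cite{Be} from extremal slices is due to Licata and Queffelec~\cite{LQ} in Dynkin type. The extra letters which we attach to a slope are modelled on the factored translations of McCammond and Sulway~\cite{MS}.

Section~\ref{prelim} recalls exceptional sequences and spherical twists. Section~\ref{tub} collects the properties of tubular type that we need. In Section~\ref{words} we construct normal words and compute their effect on top slices. The main results are proved in Section~\ref{faith}.

\smallskip
\noindent{\bf Notation.} We work over $\C$ and write $\D$ for the dual vector space. The line $\X$ is tubular with weights $p_1,\dots,p_t\ge2$, whose least common multiple is $p$. The rank of $K_0(\md)$ is $n$, and $\nu=\tau[1]$ is the Serre functor of $\md$. We put $\Hom^*(X,Y)=\bigoplus_i\Hom(X,Y[i])$. Perpendicular categories are taken in $\md$ with respect to $\Hom^*$. If $b\subset\lp a$, then $\langle a,b\rangle$ is the thick subcategory generated by $a$ and $b$.

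\section{Preliminary}\label{prelim}

\subsection{Exceptional sequences}
An object $E$ is \emph{exceptional} if $\Hom^*(E,E)=\C$. A sequence $(E_1,\dots,E_r)$ of such objects is \emph{exceptional} if $\Hom^*(E_j,E_i)=0$ for $j>i$. We consider its terms up to translation. The braid group acts on these sequences through the mutations
\[(E,F)\mapsto(L_EF,E),\qquad L_EF=\operatorname{Cone}(\Hom^*(E,F)\otimes E\to F).\]
Let $\mP$ be the set of thick subcategories of $\md$ generated by exceptional sequences, including $0$. If $a\in\mP$ is generated by $(E_1,\dots,E_r)$, we put $|a|=r$. Then $\md=\langle a,\lp a\rangle=\langle a^\perp,a\rangle$, and the Serre functor $\nu_a$ of $a$ satisfies
\begin{equation}\label{serre}
\nu_aE_r\cong L_{E_1}\cdots L_{E_{r-1}}E_r .
\end{equation}

Fix a basic tilting object $\bigoplus_uE_u$ of $\md$ with endomorphism algebra $\Lambda$, as follows. For type $(2,2,2,2)$, take the canonical tilting bundle. For $t=3$, we may take $\Lambda$ to be the incidence algebra of a product of three chains with $p_1-1,p_2-1,p_3-1$ elements~\cite{KLM}. In both cases the $E_u$, suitably ordered, form a full exceptional sequence. We identify $\md$ with $K^b(\operatorname{proj}\Lambda)$.

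\subsection{Calabi--Yau categories}\label{cy}
Let $R=\Lambda\oplus\D\Lambda$ be the trivial extension, graded with $\D\Lambda$ in degree $1$. Let $\mc$ be the bounded homotopy category of finitely generated graded projective $R$-modules. The functor $\{1\}$ raises the degrees of generators by one, and $\{-1\}$ is a Serre functor. A \emph{shift} of $Z\in\mc$ is an object $Z\{j\}[i]$. For $\iota=-\otimes_\Lambda R:\md\to\mc$ we have
\begin{equation}\label{homs}
\Hom(\iota X\{i\},\iota Y\{j\})=
\begin{cases}\Hom(X,Y)&j=i,\\ \Hom(X,\nu Y)=\D\Hom(Y,X)&j=i-1,\\0&\text{otherwise.}\end{cases}
\end{equation}
The objects $P_u=\iota E_u$ are the indecomposable projectives generated in degree $0$.

A complex $Z\in\mc$ is filtered by the subcomplexes generated in degrees $\le j$. The factors are $\iota(\gr_jZ)\{j\}$, where $\gr_j:\mc\to\md$ is the exact functor which takes the degree $j$ part of $Z\otimes_R\Lambda$. We call $\gr_jZ$ the \emph{slice} of $Z$ at level $j$. Let $\mc_{\le k}$ and $\mc_{\ge k}$ consist of the objects whose nonzero slices have level $\le k$ and $\ge k$, respectively. By \eqref{homs}, $\Hom(\mc_{\le k},\mc_{\ge k+1})=0$, and
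\begin{equation}\label{adj}
\begin{aligned}
\Hom(Z,\iota Y\{k\})&=\Hom(\gr_kZ,Y)&&\text{for }Z\in\mc_{\le k},\\
\Hom(\iota Y\{k\},Z)&=\Hom(Y,\gr_kZ)&&\text{for }Z\in\mc_{\ge k}.
\end{aligned}
\end{equation}

For $N\ge2$, let $\md_N$ be the perfect derived category of the dg algebra $\Lambda\oplus\D\Lambda[-N]$ with zero differential. For $N=2$ this is the category studied in \cite{STW,Ro}. It consists of the complexes of coherent sheaves on the total space of $\omega_\X$ supported on the zero section ({\it cf.}~\cite{Seg}). Totalization gives an exact functor $\Tot:\mc\to\md_N$ with
\begin{equation}\label{tot}
\Hom(\Tot Z,\Tot Z')=\bigoplus_j\Hom(Z,Z'\{j\}[Nj]).
\end{equation}

\subsection{Spherical twists}
Put $h(X,Y)=\sum_{i,j}\dim\Hom(X,Y\{j\}[i])$. This is symmetric by Serre duality. An object $X\in\mc$ is \emph{spherical} if $h(X,X)=2$. The two dimensions then come from $\End(X)$ and $\Hom(X,X\{-1\})$. The \emph{twist} $\T_X$ is the autoequivalence with triangles
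\[\textstyle\bigoplus_j\Hom^*(X\{j\},Z)\otimes X\{j\}\to Z\to\T_XZ\to .\]
It commutes with $\{1\}$ and does not change when $X$ is shifted. It satisfies $\T_XX\cong X\{1\}[1]$ and $\T_X\T_Y\T_X^{-1}\cong\T_{\T_XY}$ ({\it cf.}~\cite{ST}). The object $\Tot X$ is $N$-spherical, and $\Tot(\T_XZ)\cong\T_{\Tot X}(\Tot Z)$.

The following count is of the kind used in \cite{Ke}.

\begin{lem}\label{two}
Let $X,Y\in\mc$ be spherical, and suppose that $X$ is not a shift of $Y$. Then $\T_X\not\cong\T_Y$. If the two twists commute, then $h(X,Y)=0$. If they satisfy the braid relation, then $h(X,Y)=1$.
\end{lem}
\begin{proof}
If $\T_X\cong\T_Y$, the map $X\to\T_YX\cong X\{1\}[1]$ is zero. Then $X$ is a summand of a sum of shifts of $Y$, a contradiction.

Put $h=h(X,Y)$. If $h=0$, then $h(X,\T_YX)=2$. If $h>0$, the maps from $X$ to its shifts which factor through shifts of $Y$ span exactly $\Hom(X,X\{-1\})$, by Serre duality. The defining triangle then gives $h(X,\T_YX)=(h^2-1)+1=h^2$.

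If the twists commute, $\T_YX$ is a shift of $X$ by the first assertion. So $h(X,\T_YX)=2$, which forces $h=0$. If they braid, $\T_YX$ is a shift of $\T_X^{-1}Y$. So $h(X,\T_YX)=h$, which forces $h=1$.
\end{proof}

\section{Tubular type}\label{tub}

\subsection{Slopes and perpendicular categories}
We use the following facts from \cite{GL1,LM}. Every indecomposable sheaf is semistable. For $q\in\Q\cup\{\infty\}$, the indecomposable sheaves of slope $q$ form a family of pairwise orthogonal tubes. Among these, $t$ tubes have ranks $p_1,\dots,p_t$ and the others have rank one. Autoequivalences of $\md$ permute the slopes transitively. An indecomposable in a tube of rank $r$ is exceptional if and only if its quasi-length is less than $r$.

Let $\ms_q$ be the thick subcategory generated by all tubes of slope $q$. Let $\mt_{q,i}$ be generated by the $i$-th tube of rank $p_i$, and put $\mt_q=\bigoplus_i\mt_{q,i}$. An indecomposable $B$ is \emph{homogeneous} if $\tau B\cong B$. Every other indecomposable lies in some $\mt_{q,i}$.

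The next two lemmas are the forms in which we use the slope test and the reduction of \cite[Section 3]{Ge}.

\begin{lem}\label{slope}
If $Y$ is a non-exceptional indecomposable of slope $q$, then $Y^\perp$ and $\lp Y$ are contained in $\ms_q$.
\end{lem}
\begin{proof}
We may assume that $Y$ is a sheaf in a tube of rank $r$. Its subobject $B$ of quasi-length $r$ is the kernel of an endomorphism of $Y$. So $B$ lies in the thick subcategory generated by $Y$. The class of $B$ is $\tau$-invariant, so the Riemann--Roch formula gives
\[p\,\chi(B,X)=\rk B\deg X-\deg B\rk X=-p\,\chi(X,B).\]
This is nonzero for every indecomposable $X$ of slope different from $q$.
\end{proof}

\begin{lem}\label{exc}
Let $a\in\mP$. Every exceptional sequence in $a$ can be extended, on either side, to one generating $a$. The braid group acts transitively on the generating sequences of $a$. In particular $a^\perp,\lp a\in\mP$.
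\end{lem}
\begin{proof}
An autoequivalence takes any exceptional object $E$ to a vector bundle. Hence $E^\perp$ and $\lp E$ are derived categories of finite dimensional hereditary algebras~\cite{Hu}. For these categories, and for their subcategories generated by exceptional sequences, the assertions are proved in \cite{CB}. It follows that exceptional sequences extend in $\md$. So every $a\ne\md$ lies in some $E^\perp$, and \cite{CB} applies to it. Transitivity for $a=\md$ is proved in \cite{M1}.
\end{proof}

\subsection{The group $G$}
\begin{df}
The group $G$ has a generator $g_E$ for each exceptional object $E$ up to translation, and a relation $g_Eg_F=g_{L_EF}\,g_E$ for each exceptional pair $(E,F)$.
\end{df}

By Lemma~\ref{exc}, the terms of any full exceptional sequence generate $G$. For $a\in\mP$, the product $g_a=g_{E_1}\cdots g_{E_r}$ is independent of the generating sequence, and $g_{\langle a,b\rangle}=g_ag_b$. Put $\Delta=g_\md$. By \eqref{serre},
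\begin{equation}\label{conj}
g_ag_Eg_a^{-1}=g_{\nu_aE}\quad(E\in a),\qquad \Delta g_E\Delta^{-1}=g_{\tau E}.
\end{equation}
In particular $\Delta^p$ is central.

If $E$ is exceptional, then $\iota E$ is spherical. By \eqref{homs}, $\T_{\iota E}(\iota Y)\cong\iota L_EY$ for $Y\in\lp E$. Hence $g_E\mapsto\T_{\iota E}$ defines a homomorphism from $G$ to the group of isomorphism classes of autoequivalences of $\mc$. In the same way $G$ acts on $\md_N$.

\subsection{Thick subcategories of a tube}
Let $\mt=\mt_{q,i}$. For a thick subcategory $x\subset\mt$, put $x^*=\mt\cap\lp x$. Call $x$ \emph{small} if $x\in\mP$, and \emph{big} otherwise. The following lemma is essentially known ({\it cf.}~\cite{Di}).

\begin{lem}\label{tube}
We have $\mt=\langle x,x^*\rangle$, and exactly one of $x,x^*$ is small. Moreover, $x$ is big if and only if it contains a non-exceptional indecomposable.
\end{lem}
\begin{proof}
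Let $e\subset x$ and $f\subset x^*$ be generated by exceptional sequences of maximal length. Then $\mt=\langle e,m,f\rangle$ with $m=\mt\cap\lp e\cap f^\perp$, and $x=\langle e,x\cap m\rangle$. By perpendicular calculus~\cite{GL2}, $m$ is the derived category of the product of a tube of some rank $r\ge1$ and module categories of type $A$.

If $x\cap m=0$, then $x=e$ is small and $\mt=\langle x,x^*\rangle$. Suppose $x\cap m\ne0$. By maximality it contains no exceptional object. So the simple objects of its heart are pairwise Hom-orthogonal bricks of length $r$ in the tube. Any two such bricks have a nonzero map between them. Hence $x\cap m$ is generated by a single brick $B$.

If $r>1$, or if a factor of type $A$ occurs, then $m\cap\lp B\subset x^*$ contains an exceptional object. This contradicts the choice of $f$. Therefore $x\cap m=m$, and so $x^*=f$ and $\mt=\langle x,x^*\rangle$.

Finally, as in Lemma~\ref{slope}, a thick subcategory of $\mt$ containing a non-exceptional indecomposable contains an object whose class is nonzero and lies in the radical of the Euler form of $\mt$. A small subcategory has unimodular Euler form, so it contains no such object. In particular $\mt$ is big, so $x$ and $x^*$ are not both small.
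\end{proof}

By Serre duality $x^{**}=\tau^{-1}x$. So $x\mapsto x^*$ is a bijection, with inverse $x\mapsto\mt\cap x^\perp$. Define $\epsilon(x)$, $\bar x\in G$ and $\ell(x)$ by
\[
\begin{array}{llll}
\epsilon(x)=0,&\bar x=g_x,&\ell(x)=t|x|&\text{if $x$ is small},\\[2pt]
\epsilon(x)=1,&\bar x=\Delta g_{x^*}^{-1}=g_{(x^*)^\perp},&\ell(x)=t(p_i-1-|x^*|)+2&\text{if $x$ is big}.
\end{array}
\]
Note that $\ell(x)>0$ for $x\ne0$.

\begin{lem}\label{mult}
If $y\subset x^*$, then $\overline{\langle x,y\rangle}=\bar x\,\bar y$, $\ \epsilon\langle x,y\rangle=\epsilon(x)+\epsilon(y)$ and $\ell\langle x,y\rangle=\ell(x)+\ell(y)$.
\end{lem}
\begin{proof}
Write $\mt=\langle x,y,w\rangle$. By Lemma~\ref{tube}, exactly one of $x,y,w$ is big. If it is $w$, the assertions are clear. If it is $x$, they follow from $x^*=\langle y,w\rangle$. If it is $y$, they follow from $y^*=\langle w,\tau^{-1}x\rangle$ and $g_x\Delta=\Delta g_{\tau^{-1}x}$.
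\end{proof}

\subsection{Slices of rigid objects}

\begin{lem}\label{homog}
If $Z\in\mc$ and $\Hom(Z,Z[1])=0$, then no slice of $Z$ has a homogeneous summand.
\end{lem}
\begin{proof}
Write $Z_j=\gr_jZ$. The part of the differential of $Z$ which lowers the level gives maps $d_j:Z_j\to\nu Z_{j-1}[1]$. In the endomorphism complex of $Z$, the maps which lower the level form a subcomplex. The long exact sequence and the hypothesis show that
\[\partial:\bigoplus_j\Hom(Z_j,Z_j[1])\to\bigoplus_j\Hom(Z_j,\nu Z_{j-1}[2])\]
is injective, where $\partial$ is the graded commutator with $(d_j)$.

Let $B$ be homogeneous, and let $w:B\to\tau B[1]\cong B[1]$ be the connecting map of its Auslander--Reiten triangle. Let $I$ be the ideal of $\md$ generated by the maps $w[m]$. It is stable under $[1]$ and $\nu$. Composing $w$ with a radical map on either side gives zero. So for indecomposable $X$ and $Y$, the space $I(X,Y)$ is one-dimensional if $(X,Y)\cong(B[m],B[m+1])$ for some $m$, and is zero otherwise.

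Let $u_{j,m}$ be the multiplicity of $B[m]$ in $Z_j$. The map $\partial$ embeds $\bigoplus_jI(Z_j,Z_j[1])$ in $\bigoplus_jI(Z_j,\nu Z_{j-1}[2])$. Since $\nu B\cong B[1]$, this gives
\[\sum_{j,m}u_{j,m}^2\le\sum_{j,m}u_{j,m}\,u_{j-1,m-2}.\]
Hence $\sum(u_{j,m}-u_{j-1,m-2})^2\le0$. As $u$ has finite support, $u=0$.
\end{proof}

\section{Normal words}\label{words}

\subsection{Blocks and words}
Fix a slope $q$. A thick subcategory $x\subset\mt_q$ has components $x_i\subset\mt_{q,i}$. Put $x^*=\mt_q\cap\lp x$ and $\ell(x)=\sum_i\ell(x_i)$. We call $x$ \emph{mixed} if it has both small and big components. Let $A_i\subset G$ be generated by the $g_E$ with $E\in\mt_{q,i}$. These subgroups commute with each other and are normalized by $\Delta$.

\begin{df}
An \emph{exceptional block} is a single letter $a\in\mP$. Its value is $g_a$, and $\ell(a)=t|a|$.

A \emph{$q$-block} is a nonempty sequence of letters $(x^1,\dots,x^k)$, each a thick subcategory of $\mt_q$, such that $z=\sum_j\epsilon(x^j_i)$ is independent of $i$. With $f_i=\bar x^1_i\cdots\bar x^k_i\in\Delta^zA_i$, its value is
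\[\Delta^z\prod_i(\Delta^{-z}f_i)=\Big(\prod_if_i\Delta^{-z}\Big)\Delta^z .\]
\end{df}

The concatenation of two $q$-blocks is a $q$-block, and its value is the product of their values.

A $q$-block $(x)$ of length one has only small or only big components. We identify it with the exceptional block $x$ in the first case, and with $(x^*)^\perp$ in the second. This preserves the value. It also preserves $\ell$, since $n=2+\sum(p_i-1)$. By Lemma~\ref{tube}, an exceptional block $a$ arises in this way whenever $a\subset\ms_q$ or $\lp a\subset\ms_q$, and then $x=a\cap\mt_q$.

A $q$-block is \emph{long} if it has length at least two and is not a concatenation of two $q$-blocks. The first and last letters of a long block are mixed. In particular $z<k$.

A \emph{word} is a finite sequence of blocks, possibly of different slopes. Its value is the product of their values. If its letters are $c_1,\dots,c_k$, its \emph{weight} is $\sum_jj\,\ell(c_j)$. Cutting or merging $q$-blocks changes neither the value nor the weight.

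\begin{df}
A word is \emph{normal} if each of its blocks is a nonzero exceptional block or a long block, and the following conditions hold.
\begin{itemize}
\item[(N1)] Consecutive letters $x,y$ of a long block satisfy $x^*\cap y=0$.
\item[(N2)] If $a$ is the last letter of a block and $b$ is the first letter of the next block, then every indecomposable in $\lp a\cap b$ is homogeneous.
\end{itemize}
\end{df}

\begin{prop}\label{normal}
For every $g\in G$ there is $m\ge0$ such that $\Delta^mg$ is the value of a normal word.
\end{prop}
\begin{proof}
We have $g_E^{-1}=\Delta^{-1}g_{E^\perp}$. So by \eqref{conj}, some $\Delta^mg$ is the value of a word. Choose such a word of minimal weight. Cut it into exceptional and long blocks, and delete the exceptional blocks equal to $0$.

Suppose that consecutive letters $x,y$ of a $q$-block satisfy $d=x^*\cap y\ne0$. Then $y=\langle d,y\cap d^*\rangle$. Replace $(x,y)$ by $(\langle x,d\rangle,y\cap d^*)$. By Lemma~\ref{mult}, we get a $q$-block with the same value, and the weight drops by $\ell(d)$. This is impossible. So (N1) holds, even for blocks obtained by merging two adjacent $q$-blocks.

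Now let $a,b$ be as in (N2), and suppose that $Y\in\lp a\cap b$ is an indecomposable lying in some $\mt_{q,i}$.

Case 1: $Y$ is exceptional. Replace $(a,b)$ by $(\langle a,Y\rangle,b\cap\lp Y)$. An exceptional block remains exceptional by Lemma~\ref{exc}. If $a$ ends a long block, then $a$ is mixed, so that block has slope $q$ by Lemma~\ref{slope}. If $b$ begins a long block, that block has slope $q$ because $Y\in b$. By Lemma~\ref{mult}, such blocks remain $q$-blocks. In all cases the value of the first block is multiplied by $g_Y$ on the right, and that of the second by $g_Y^{-1}$ on the left. The weight drops by $t$, a contradiction.

Case 2: $Y$ is not exceptional. By Lemma~\ref{slope}, $a\subset Y^\perp\subset\ms_q$ and $\lp b\subset\lp Y\subset\ms_q$. Together with $Y\in b$, this shows that both blocks are $q$-blocks. Merge them. The letters $x,y$ at the junction satisfy $Y\in x^*\cap y$, which was excluded above.
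\end{proof}

\subsection{The behavior of top slices}
Suppose that $g\in G$ maps $\iota\md$ into $\mc_{\le k}$, and put $F=\gr_k\circ g\circ\iota$. The filtration by levels shows that
\begin{equation}\label{top}
gZ\in\mc_{\le m+k}\quad\text{and}\quad\gr_{m+k}(gZ)\cong F(\gr_mZ)\qquad\text{for }Z\in\mc_{\le m}.
\end{equation}
We write $\ker F$ for the subcategory of objects annihilated by $F$.

\begin{lem}\label{single}
Let $a\in\mP$. Then $g_a(\iota\md)\subset\mc_{\le1}$. The functor $\gr_1g_a\iota$ takes values in $a$ and has kernel $\lp a$. Moreover $\Delta(\iota\md)=\iota\md\{1\}$, and $\Delta(\iota E)\cong\iota(\tau E)\{1\}[2]$ for exceptional $E$.
\end{lem}
\begin{proof}
For $Y\in\lp a$, the object $g_a\iota Y$ is $\iota$ of an iterated left mutation of $Y$, so it lies in $\iota\md$. For exceptional $E\in a$, choose a generating sequence of $a$ ending with $E$. Then \eqref{serre} gives $g_a\iota E\cong\iota(\nu_aE)\{1\}[1]$. Hence $g_a$ restricts to an equivalence $\iota a\to\iota a\{1\}$. The assertions now follow from $\md=\langle a,\lp a\rangle$.
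\end{proof}

\begin{lem}\label{long}
Let $g$ be the value of a long $q$-block $(x^1,\dots,x^k)$ satisfying {\rm(N1)}. Then $g(\iota\md)\subset\mc_{\le k}$. The functor $F=\gr_kg\iota$ takes values in $x^1$ and has kernel $\lp x^k$.
\end{lem}
\begin{proof}
Let $\mc_{q,i}$ consist of the objects with all slices in $\mt_{q,i}$. These categories are pairwise orthogonal. Let $\mc_q$ be their direct sum. Each $\mc_{q,i}$ is stable under $\Delta^{\pm1}$ and $A_i$, and its objects are fixed by $A_j$ for $j\neq i$. So $g$ acts on the objects of $\mc_{q,i}$ as $f_i=\bar x^1_i\cdots\bar x^k_i$.

By Lemma~\ref{single}, the restriction of $\gr_1\bar x^j_i\iota$ to $\mt_{q,i}$ takes values in $x^j_i$ and has kernel $(x^j_i)^*$. Using \eqref{top} and (N1), we obtain
\begin{equation}\label{intube}
g(\iota\mt_q)\subset\mc_{\le k},\qquad F(\mt_q)\subset x^1,\qquad \mt_q\cap\ker F=(x^k)^*.
\end{equation}
It remains to pass from $\mt_q$ to $\md$. We need two observations.

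First, for $Y\in\md$, the slices of $g\iota Y$ at levels other than $z$ lie in $\mt_q$. Indeed, this holds for $\Delta^z\iota Y$, and it is preserved by twists along objects of $\mc_q$ and their inverses. As $z<k$, it applies to all levels $\ge k$.

Second, for $0\ne V\in\mt_q$, the object $V'=g^{-1}\iota V\{k\}\in\mc_q$ lies in $\mc_{\ge0}$. Indeed, let $U\in\mt_q$ be its lowest nonzero slice, at level $j$. By \eqref{adj},
\[\Hom(g\iota U\{j\},\iota V\{k\})=\Hom(\iota U\{j\},V')\ne0.\]
So $j\ge0$ by \eqref{intube}.

Suppose that the highest nonzero slice $V$ of $g\iota Y$ has level $m>k$. Then $V\in\mt_q$, and
\[0\ne\Hom(g\iota Y,\iota V\{m\})=\Hom(\iota Y,V'\{m-k\}).\]
This is impossible because $V'\{m-k\}\in\mc_{\ge1}$. Thus $g(\iota\md)\subset\mc_{\le k}$ and $F(\md)\subset\mt_q$. By \eqref{adj},
\begin{equation}\label{FR}
\Hom^*(FY,V)\cong\Hom^*(Y,\gr_0V')\qquad(Y\in\md,\ V\in\mt_q).
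\end{equation}
Therefore $\ker F=\lp y$, where $y\subset\mt_q$ is generated by the objects $\gr_0V'$. By \eqref{intube} we have $y^*=(x^k)^*$, and so $y=x^k$.

Finally let $V\in\mt_q\cap(x^1)^\perp$. Taking $Y=\gr_0V'$ in \eqref{FR} and using \eqref{intube}, we get $\gr_0V'=0$. Hence $\Hom^*(FY,V)=0$ for all $Y\in\md$. This means that $FY\in(\mt_q\cap(x^1)^\perp)^*=x^1$.
\end{proof}

\section{Faithfulness}\label{faith}

\subsection{The action of $G$}

\begin{thm}\label{graded}
If $g\in G$ maps $\iota\md$ into $\iota\md\{m\}$, then $g=\Delta^m$. In particular, $G$ acts faithfully on $\mc$.
\end{thm}
\begin{proof}
By Proposition~\ref{normal} and Lemma~\ref{single}, we may assume that $g$ is the value of a normal word. The empty word is trivial, so suppose that it has $r\ge1$ blocks and $k$ letters. Let the $j$-th block have value $g_j$, first letter $b_j$ and last letter $a_j$. Let $F_j$ be its functor from Lemma~\ref{single} or Lemma~\ref{long}. It takes values in $b_j$ and has kernel $\lp a_j$.

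Since $a_r\ne0$, there is an exceptional object $E\notin\lp a_r$. Put $Y_j=F_j\cdots F_rE\in b_j$, so that $Y_r\ne0$. By \eqref{top}, $Y_j$ is a slice of the spherical object $g_j\cdots g_r\iota E$. By Lemma~\ref{homog}, it has no homogeneous summand. So if $Y_j\ne0$ and $j>1$, then $Y_j\notin\lp a_{j-1}$ by (N2), that is, $Y_{j-1}\ne0$. By induction $\gr_k(g\iota E)\cong Y_1\ne0$. Hence $m=k$.

By hypothesis, $F_1\cdots F_r$ now annihilates no nonzero object, so $\lp a_r=0$. If $a$ is mixed, or if $a\in\mP\setminus\{\md\}$, then $\lp a$ contains a non-homogeneous indecomposable. Thus the last block is the exceptional block $\md$. Applying (N2) repeatedly, we see that every block is $\md$. Therefore $g=\Delta^k$.
\end{proof}

\begin{cor}\label{ungraded}
The centre of $G$ is $\langle\Delta^p\rangle\cong\mathbb Z$. The subgroup of $G$ which fixes every $\Tot P_u\in\md_N$ up to isomorphism is trivial for $N\ge3$, and is $\langle\Delta^p\rangle$ for $N=2$.
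\end{cor}
\begin{proof}
Suppose that $gP_u\cong P_u\{m_u\}[r_u]$ for all $u$. If $u\ne v$ and $\Hom(E_u,E_v)\ne0$, then $P_v$ is the only shift of $P_v$ which receives a nonzero map from $P_u$. Since $\Lambda$ is connected, $(m_u,r_u)=(m,r)$ is independent of $u$. By Theorem~\ref{graded}, $g=\Delta^m$. By Lemma~\ref{single}, $r=2m$ and $\tau^mE_u\cong E_u$ for all $u$. As $\tau$ has order $p$ on $K_0(\md)$, we get $p\mid m$.

By Lemma~\ref{two}, a central element satisfies the assumption above. This proves the first assertion.

If $g$ fixes every $\Tot P_u$, then \eqref{tot} and $\End(P_u)=\C$ show that the assumption holds with $r_u=Nm_u$. So $g=\Delta^m$ with $p\mid m$ and $(N-2)m=0$. Conversely, $\Delta^p$ fixes every $\Tot P_u$ when $N=2$.
\end{proof}

\subsection{The discriminant complement}
From now on $t=3$. The polynomial $x^{p_1}+y^{p_2}+z^{p_3}$ is a simple elliptic singularity with Milnor number $n$, and it belongs to a Legendre family $f_\lambda$. Following \cite{HR}, let $M=\C^{n-1}\times\mathbb H$ parametrize the unfolding $f_\lambda+\sum_js_jm_j$. Here $\mathbb H$ is the universal cover of the $\lambda$-line $\C\setminus\{0,1\}$, and $m_1=1,m_2,\dots,m_{n-1}$ are monomials of smaller weighted degree than $f_\lambda$.

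Let $\Sigma\subset M$ be the discriminant, where $0$ is a critical value, and put $\Pi=\pi_1(M\setminus\Sigma)$. Since $\Sigma$ is irreducible, its meridians form one conjugacy class. Let $W$ be the group generated by the reflections of $K_0(\md)$ in the classes of exceptional objects, for the symmetrized Euler form. We use the following results.
\begin{itemize}
\item[(S1)] (Looijenga~\cite{Lo}.) The group $\Pi$ is also the fundamental group of the local discriminant complement of each $f_\lambda$. The quotient of $M\setminus\Sigma$ by the weighted $\C^*$-action is the regular orbit space of $W$, regarded as an orbifold.
\item[(S2)] (Jaworski; Hertling and Roucairol~\cite[Theorems 6.2 and 7.1]{HR}.) The map sending a point of $M$ to its critical values is a covering over the space of configurations of $n$ distinct points. For a fixed configuration and a fixed distinguished system of paths, taking vanishing cycles is a bijection from the fibre onto the set of distinguished bases of the Milnor lattice up to signs.
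\end{itemize}

By the Thom--Sebastiani formula~\cite[(2.26)]{HR}, the Euler matrix of $(E_u)$ is the Stokes matrix of a distinguished basis. Fix any full exceptional sequence and distinguished basis with the same matrix, and use them to identify $K_0(\md)$ with the Milnor lattice. Exceptional sheaves are determined by their classes~\cite{M2}. So by Lemma~\ref{exc}, full exceptional sequences correspond bijectively to distinguished bases up to signs, compatibly with the braid group actions.

\begin{prop}\label{pi}
There is a surjection $\varphi:G\to\Pi$ which sends the generators of each full exceptional sequence to the meridians of the corresponding distinguished basis. It is an isomorphism.
\end{prop}
\begin{proof}
Let $M_-\subset M$ be the set where all critical values have negative real part. By scaling and translating the critical values, it retracts onto a copy of $\mathbb H$. We use it as the base point of $\Pi$.

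Fix a configuration in the left half plane and a distinguished system of paths to $0$. For a point $s$ over this configuration, the paths give meridians $\gamma_1,\dots,\gamma_n$ in the $s_1$-line through $s$. They generate $\Pi$ by the Zariski--van Kampen theorem. By (S2), a braid in the half plane lifts to a path in $M_-$. An elementary braid changes the distinguished basis by a mutation. With loops composed like maps, it changes the meridians by
\[(\gamma_i,\gamma_{i+1})\mapsto(\gamma_i\gamma_{i+1}\gamma_i^{-1},\gamma_i).\]
So (S2) gives a braid-equivariant map $(E_1,\dots,E_n)\mapsto(\gamma_1,\dots,\gamma_n)$.

Mutations move $E_i$ and $\gamma_i$ to the last position without changing them. By Lemma~\ref{exc} for $E_i^\perp$, the sequences ending with $E_i$ form one orbit of the braid group on the first $n-1$ strands. Hence $\gamma_i$ depends only on $E_i$, and $g_{E_i}\mapsto\gamma_i$ defines the surjection $\varphi$.

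For injectivity, let $N\ge4$, and let $Q$ be the Milnor fibre of
\[x^{p_1}+y^{p_2}+z^{p_3}+w_1^2+\dots+w_{N-2}^2.\]
The symplectic monodromy $\Pi\to\pi_0\operatorname{Symp}_c(Q)$ sends the meridians of a distinguished basis to the Dehn twists along its vanishing spheres $V_1,\dots,V_n$. We need three facts.
\begin{itemize}
\item[(F1)] The directed $A_\infty$-algebra $\mathcal A$ of the $V_i$ is derived equivalent to $\Lambda$ \cite{FU}. So the $V_i$ correspond to a full exceptional sequence $(E_i)$.
\item[(F2)] After at least two suspensions, the full $A_\infty$-algebra of the $V_i$ in the Fukaya category of $Q$ is the trivial extension $\mathcal A\oplus\D\mathcal A[-N]$ \cite{Se2}. So the $V_i$ generate $\md_N$, with $V_i$ corresponding to $\Tot\iota E_i$.
\item[(F3)] Dehn twists act on objects of the Fukaya category as spherical twists~\cite[Corollary 17.17]{Se1}.
\end{itemize}
First use the sequence of (F1) to identify the lattices. Suppose that $\varphi(g)$ has trivial symplectic monodromy. Compactly supported isotopies of $Q$ are Hamiltonian, and they preserve the grading which is trivial at infinity. So by (F2) and (F3), $g$ fixes each $\Tot\iota E_i$. The same applies to the vanishing spheres of every other distinguished basis, which arise from the $V_i$ by Dehn twists. By Lemma~\ref{exc}, $g$ therefore fixes every $\Tot P_u$. Corollary~\ref{ungraded} gives $g=1$.

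Any other identification of the lattices differs from this one by a mutation-preserving permutation of the exceptional sheaves. This changes $\varphi$ by an automorphism of $G$.
\end{proof}

The proof shows more than the injectivity of $\varphi$. The symplectic monodromy does not change along the family $f_\lambda$, so we obtain the following.

\begin{cor}\label{symp}
Consider a singularity of type $\widetilde E_6$, $\widetilde E_7$ or $\widetilde E_8$ in at least five variables, with Milnor fibre $Q$. Its symplectic monodromy $\Pi\to\pi_0\operatorname{Symp}_c(Q)$ is injective.
\end{cor}

\subsection{The elliptic Artin group}
The group $\Art$ has generators $\alpha,\beta$ and $\sigma_{i,j}$ for $1\le i\le3$ and $1\le j<p_i$. The pairs $(\alpha,\sigma_{i,1})$, $(\beta,\sigma_{i,1})$ and $(\sigma_{i,j},\sigma_{i,j+1})$ satisfy the braid relation. All other pairs except $(\alpha,\beta)$ commute. With $\rho=\alpha\beta$, the remaining relations are
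\[(\rho\sigma_{i,1})^2=(\sigma_{i,1}\rho)^2,\qquad[\sigma_{j,1},\,\sigma_{i,1}\rho\sigma_{i,1}\rho^{-1}]=1\quad(i\ne j).\]
\begin{itemize}
\item[(S3)] (Van der Lek~\cite{vdL}, Yamada~\cite{Ya}; see also \cite{STW}.) There is an isomorphism $\psi:\Art\to\Pi$ which sends the generators to meridians.
\end{itemize}

Let $S_{i,1}$ be the simple sheaf at the $i$-th weighted point with $\Hom(\mathcal O,S_{i,1})\ne0$, and put $S_{i,j+1}=\tau S_{i,j}$. Then $\mathcal O,\mathcal O(\vec c)$, followed by the $S_{i,j}$ with $j<p_i$, form a full exceptional sequence.

\begin{lem}\label{kappa}
Sending $\alpha,\beta,\sigma_{i,j}$ to $g_{\mathcal O},g_{\mathcal O(\vec c)},g_{S_{i,j}}$ defines a surjection $\kappa:\Art\to G$.
\end{lem}
\begin{proof}
Let $(E,F)$ be an exceptional pair. The elements $g_E,g_F$ commute if $\Hom^*(E,F)=0$, and they braid if $\dim\Hom^*(E,F)=1$. This gives the relations between pairs.

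Put $S=S_{i,1}$ and $\rho=g_{\mathcal O}g_{\mathcal O(\vec c)}$. Then $\rho g_S\rho^{-1}=g_{S'}$, where $S'$ is the cokernel of $\mathcal O\to\mathcal O(\vec c-\vec x_i)$. It lies in the tube of $S$, which gives the commutator relation.

The category $a=\langle\mathcal O,\mathcal O(\vec c),S\rangle$ is the derived category of a line of weight type $(2)$ \cite{GL2}, and $S$ lies in its tube of rank two. By \eqref{conj}, $g_a^2=(\rho g_S)^2$ commutes with $g_S$. This is the remaining relation.
\end{proof}

Through $\kappa$, the group $\Art$ acts on $\md_N$ by spherical twists. The next lemma lets us compare $\kappa$ with $\varphi^{-1}\psi$ without matching their generators.

\begin{lem}\label{hopf}
Let $\theta:G\to G$ be a surjective homomorphism which sends each $g_E$ to a conjugate of some $g_{E'}$. Then $\theta$ is injective.
\end{lem}
\begin{proof}
Each $\theta(g_E)$ acts on $\mc$ as the twist along a spherical object $X_E$. For an exceptional pair $(E,F)$, we claim that $X_E$ is not a shift of $X_F$. Otherwise $\theta(g_E)=\theta(g_F)$ by Theorem~\ref{graded}. Extending the pair to a full sequence, we see that the quotient $W$ of $G$ is generated by $n-1$ reflections. This is impossible, because the images of the maps $w-1$, $w\in W$, span $K_0(\md)\otimes\Q$.

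Put $X_u=X_{E_u}$. The indices $u$ form a product of chains, ordered so that $\Hom(E_u,E_v)\ne0$ exactly when $u\le v$. Let $u\ne v$. By Lemma~\ref{two}, $h(X_u,X_v)$ is $1$ if $u$ and $v$ are comparable, and is $0$ otherwise.

For $u<v<w$, the objects $E_u$ and $L_{E_v}E_w$ are orthogonal. So Lemma~\ref{two} gives $h(X_u,\T_{X_v}X_w)=0$. This means that the nonzero maps $X_u\to X_v\to X_w$, taken with the appropriate shifts, have nonzero composite.

Let $o$ be the least index. Shift each $X_v$ so that there is a nonzero map $f_{ov}:X_o\to X_v$. For $o<v<w$, there is then a unique $f_{vw}:X_v\to X_w$ with $f_{vw}f_{ov}=f_{ow}$. These maps satisfy $f_{vw}f_{uv}=f_{uw}$. So $X=\bigoplus X_u$ has $\End(X)\cong\Lambda$, and $\Hom(X,X\{-1\})\cong\D\Lambda$ by Serre duality. By the values of $h$, there are no other maps from $X$ to its shifts.

By tilting theory~\cite{Kel}, there is a fully faithful exact functor $\Phi:\mc\to\mc$ with $\Phi(P_u\{j\})\cong X_u\{j\}$. It preserves the triangles which define the twists, so $\Phi(gZ)\cong\theta(g)\Phi(Z)$ for all $g$ and $Z$. If $\theta(g)=1$, then $gP_u\cong P_u$ for all $u$. Hence $g=1$ by Theorem~\ref{graded}.
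\end{proof}

\begin{thm}\label{main}
The map $\kappa:\Art\to G$ is an isomorphism. The action of $\Art$ on $\md_N$ is faithful for $N\ge3$. For $N=2$, its kernel is the centre of $\Art$, which is infinite cyclic.
\end{thm}
\begin{proof}
Lemma~\ref{hopf} applies to $\theta=\kappa\psi^{-1}\varphi$. Since $\psi^{-1}\varphi$ is surjective, $\kappa$ is injective. By Corollary~\ref{ungraded}, it remains to show that $\Delta^p$ acts on $\md_2$ as the identity functor.

The twists along the $P_u$ are given by complexes of graded $R$-bimodules, and hence so is $\Psi=\Delta^p\{-p\}[-2p]$. As $\Psi$ fixes each $P_u$, it is induced by a graded automorphism of $R$ which fixes the vertex idempotents. The poset of $\Lambda$ has a least element, so this automorphism is inner on $\Lambda$. We may therefore assume that it is the identity on $\Lambda$. It then acts on the bimodule $\D\Lambda$ by a scalar $c$.

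Serre duality gives a trace $\Hom(X,X\{-1\})\cong\C$ for each spherical $X$. A twist multiplies it by a scalar. If $h(X,Y)\ne0$, the scalars for $X$ and $Y$ agree, since the trace pairing is perfect and cyclic. Every $X$ has $h(X,P_u)\ne0$ for some $u$, and $\Lambda$ is connected. So the scalar is independent of $X$, and it defines a character of $G$.

The twist $g_{S_{1,1}}$ acts as the identity on $\iota S_{2,1}$ and on the maps between its shifts, so the character is trivial on it. The generators of $\Art$ are all conjugate, so the character is trivial. Thus $c=1$, and $\Delta^p$ is given by the bimodule $R\{p\}[2p]$. For $N=2$ this totalizes to the diagonal bimodule.
\end{proof}

The choice of the exceptional sequence in Lemma~\ref{kappa} does not matter. Indeed, the relations of $\Art$ preserve word length, while $\Delta^p$ has positive length. So any surjection $\Art\to G/\langle\Delta^p\rangle$ which sends the generators to conjugates of twists $g_E$ lifts to a homomorphism to $G$. When the generators go to a full exceptional sequence, the lift is surjective, and the proof above shows that it is an isomorphism.

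\begin{cor}
The word problem in $\Art$ is solvable.
\end{cor}
\begin{proof}
By Theorems~\ref{graded} and~\ref{main}, a word is trivial if and only if it sends each $P_u$ to a complex whose minimal model is $P_u$. This can be checked by linear algebra over $\Q$.
\end{proof}

Finally, we recall the theorem of Rota~\cite{Ro}. The central charge makes $\Stab^\dagger$ a connected covering of the regular orbit space of $W$. Its deck group is the group of twists of $\md_2$, and its monodromy is induced by the action of $\Art$.

\begin{cor}\label{stab}
The space $\Stab^\dagger$ is simply connected.
\end{cor}
\begin{proof}
By (S1), the fundamental group of the regular orbit space is the quotient of $\Pi$ by the class of a $\C^*$-orbit. The coordinate $s_1$ has weight $p$, so this class is $(\gamma_1\cdots\gamma_n)^{p}=\varphi(\Delta^{p})$. It generates the centre of $\Pi$, by Proposition~\ref{pi} and Corollary~\ref{ungraded}. Hence this fundamental group is $\Art$ modulo its centre. By Theorem~\ref{main}, it maps isomorphically onto the deck group. So the covering is universal.
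\end{proof}

\begin{thebibliography}{STW}
\bibitem[Ar]{Ar} V. I. Arnold, \emph{Some remarks on symplectic monodromy of Milnor fibrations}, in: The Floer Memorial Volume, Birkh\"auser, 1995.
\bibitem[Be]{Be} D. Bessis, \emph{The dual braid monoid}, Ann. Sci. \'Ec. Norm. Sup\'er. 36 (2003).
\bibitem[BT]{BT} C. Brav, H. Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. 351 (2011).
\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Exceptional sequences of representations of quivers}, CMS Conf. Proc. 14 (1993).
\bibitem[Di]{Di} N. Dichev, \emph{Thick subcategories for quiver representations}, thesis, Paderborn, 2009.
\bibitem[FU]{FU} M. Futaki, K. Ueda, \emph{Homological mirror symmetry for Brieskorn--Pham singularities}, Selecta Math. 17 (2011).
\bibitem[GL1]{GL1} W. Geigle, H. Lenzing, \emph{A class of weighted projective curves arising in representation theory of finite dimensional algebras}, Lecture Notes in Math. 1273 (1987).
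\bibitem[GL2]{GL2} W. Geigle, H. Lenzing, \emph{Perpendicular categories with applications to representations and sheaves}, J. Algebra 144 (1991).
\bibitem[Ge]{Ge} S. Geng, \emph{Mutation of tilting bundles of tubular type}, arXiv:1904.02620.
\bibitem[HR]{HR} C. Hertling, C. Roucairol, \emph{Distinguished bases and Stokes regions for the simple and the simple elliptic singularities}, arXiv:1806.00996.
\bibitem[Hu]{Hu} T. H\"ubner, \emph{Exzeptionelle Vektorb\"undel und Reflektionen an Kippgarben \"uber projektiven gewichteten Kurven}, thesis, Paderborn, 1996.
\bibitem[IUU]{IUU} A. Ishii, K. Ueda, H. Uehara, \emph{Stability conditions on $A_n$-singularities}, J. Differential Geom. 84 (2010).
\bibitem[Ke]{Ke} A. Keating, \emph{Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. 7 (2014).
\bibitem[Kel]{Kel} B. Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 27 (1994).
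\bibitem[KS]{KS} M. Khovanov, P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002).
\bibitem[KLM]{KLM} D. Kussin, H. Lenzing, H. Meltzer, \emph{Triangle singularities, ADE-chains, and weighted projective lines}, Adv. Math. 237 (2013).
\bibitem[vdL]{vdL} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.
\bibitem[LM]{LM} H. Lenzing, H. Meltzer, \emph{Sheaves on a weighted projective line of genus one, and representations of a tubular algebra}, CMS Conf. Proc. 14 (1993).
\bibitem[LQ]{LQ} A. Licata, H. Queffelec, \emph{Braid groups of type ADE, Garside monoids, and the categorified root lattice}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem[Lo]{Lo} E. Looijenga, \emph{On the semi-universal deformation of a simple-elliptic hypersurface singularity, I and II}, Topology 16 (1977) and 17 (1978).
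\bibitem[MS]{MS} J. McCammond, R. Sulway, \emph{Artin groups of Euclidean type}, Invent. Math. 210 (2017).
\bibitem[M1]{M1} H. Meltzer, \emph{Exceptional sequences for canonical algebras}, Arch. Math. 64 (1995).
\bibitem[M2]{M2} H. Meltzer, \emph{Exceptional vector bundles, tilting sheaves and tilting complexes for weighted projective lines}, Mem. Amer. Math. Soc. 171 (2004).
\bibitem[Ne]{Ne} G. Neaime, \emph{Cancellative elliptic Artin monoids}, arXiv:2501.18267.
\bibitem[QW]{QW} Y. Qiu, J. Woolf, \emph{Contractible stability spaces and faithful braid group actions}, Geom. Topol. 22 (2018).
\bibitem[Ro]{Ro} F. Rota, \emph{The stability manifold of local orbifold elliptic quotients}, J. Lond. Math. Soc. 106 (2022).
\bibitem[Sa]{Sa} K. Saito, \emph{Second homotopy classes associated with non-cancellative monoids}, arXiv:2312.16951.
\bibitem[Seg]{Seg} E. Segal, \emph{The $A_\infty$ deformation theory of a point and the derived categories of local Calabi--Yaus}, J. Algebra 320 (2008).
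\bibitem[Se1]{Se1} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.
\bibitem[Se2]{Se2} P. Seidel, \emph{Suspending Lefschetz fibrations, with an application to local mirror symmetry}, Comm. Math. Phys. 297 (2010).
\bibitem[ST]{ST} P. Seidel, R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).
\bibitem[STW]{STW} Y. Shiraishi, A. Takahashi, K. Wada, \emph{On Weyl groups and Artin groups associated to orbifold projective lines}, J. Algebra 453 (2016).
\bibitem[Ya]{Ya} H. Yamada, \emph{Elliptic root system and elliptic Artin group}, Publ. Res. Inst. Math. Sci. 36 (2000).
\end{thebibliography}

\end{document}
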